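\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{main}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}
\title[Periodic NLS with randomized $L^2$ data]{Almost sure local well-posedness of periodic nonlinear Schr\"odinger equations with arbitrary $L^2$ data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study nonlinear Schr\"odinger equations on $\T^d$ whose initial datum is obtained by randomizing the signs of the Fourier coefficients of an arbitrary $L^2$ function. We prove almost sure local well-posedness in every dimension and for every monomial nonlinearity. The Picard series converges on a time interval which depends only on the mass and on the probability of the exceptional set. Its sum is the limit of smooth solutions, and it is Lipschitz, in probability, with respect to the function being randomized. For $d\ge2$, the Picard iterates of the cubic equation can diverge for data lying in every negative Sobolev space. As an application, we solve the \emph{dependently randomized Gross-Pitaevskii hierarchy} of Sohinger and Staffilani for all factorized $L^2$ data, which their non-resonance condition excludes.

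The proof is an induction on the number of Fourier modes, ordered by the size of their coefficients. In place of Strichartz estimates, it uses two combinatorial bounds on the paraboloid. Both come from the fact that $\R^d$ does not contain $d+1$ nonzero pairwise orthogonal vectors.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background: The randomized hierarchy and the NLS with random data}
Let $\T^d=\R^d/2\pi\Z^d$, with normalized measure. Let $(h_\xi)_{\xi\in\Z^d}$ be independent random variables on $(\Omega,\PP)$, equal to $\pm1$ with probability $\frac12$. We write $R^\omega$ for the Fourier multiplier with symbol $h_\xi(\omega)$, and we call $\phi^\omega:=R^\omega\phi$ the \emph{randomization} of $\phi$.

The Gross-Pitaevskii hierarchy describes the marginals $\gamma^{(k)}$ of a Bose gas in the limit of infinitely many particles. Its collision operators are $B_{j,k+1}\gamma=\mathrm{Tr}_{k+1}[\delta(x_j-x_{k+1}),\gamma]$. In order to reach low regularity on the torus, Sohinger and Staffilani \cite{SoSt} inserted random signs into these operators. With $R_k:=(R^\omega)^{\otimes k}$, their definition amounts to
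\[
[B_{j,k+1}]^\omega\gamma:=R_k\,B_{j,k+1}(R_{k+1}\gamma R_{k+1})\,R_k .
\]
The resulting \emph{dependently randomized hierarchy} is
\begin{equation}\label{GP}
i\partial_t\gamma^{(k)}+(\Delta_{\vec x_k}-\Delta_{\vec x_k'})\gamma^{(k)}=\sum_{j=1}^k[B_{j,k+1}]^\omega\gamma^{(k+1)},\qquad k\ge1 .
\end{equation}
Sohinger \cite{So} constructed local solutions of \eqref{GP} at every regularity $\alpha\ge0$ by summing the Duhamel expansion. His data are required to be \emph{non-resonant}: on their Fourier support, the moduli of all frequencies are strictly ordered. This prevents the random signs from pairing with each other. It also excludes the factorized data $|\phi\rangle\langle\phi|^{\otimes k}$, which represent condensates.

For factorized data, \eqref{GP} reduces to the cubic nonlinear Schr\"odinger equation (NLS) with initial datum $\phi^\omega$; compare \cite{SoSt}. One is thus led to a basic question of the probabilistic Cauchy theory. \emph{Is the periodic NLS almost surely locally well-posed for the randomization of every $\phi\in L^2$?} We show that it is.

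\subsection{Statement of the problem. Main results}
Fix $d\ge1$, $p\ge2$, $\lambda\in\mathbb C$ and signs $\iota_1,\dots,\iota_p$. With $u^+:=u$ and $u^-:=\bar u$, we consider
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=\lambda\, u^{\iota_1}\cdots u^{\iota_p}\quad\text{on }\T^d,\qquad u(0)=\phi^\omega .
\end{equation}
This includes $\pm|u|^{p-1}u$ for all odd $p$. The \emph{Picard series} $\sum_k u^{(k)}$ is given by $u^{(0)}=e^{it\Delta}\phi^\omega$ and
\begin{equation}\label{Picard}
u^{(k)}(t)=-i\lambda\sum_{k_1+\dots+k_p=k-1}\int_0^te^{i(t-t')\Delta}\prod_{i=1}^p\big(u^{(k_i)}(t')\big)^{\iota_i}\,dt' .
\end{equation}
We abbreviate $C([-T,T];L^2(\T^d))$ by $C_TL^2$.

\begin{main}\label{T1}
Given $M,\varepsilon>0$, there exist $T>0$ and constants $C_r$, $2\le r<\infty$, depending only on $d,p,\lambda,M,\varepsilon$, with the following property. For every $\phi$ with $\|\phi\|_{L^2}\le M$, there is an event $\cG$ with $\PP(\cG)\ge1-\varepsilon$ such that:
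\begin{itemize}
\item[i)] For all $k$ and $r$,
\[
\sup_{|t|\le T,\ x\in\T^d}\|u^{(k)}(t,x)\|_{L^r(\cG)}\le C_r2^{-k}.
\]
For almost every $\omega\in\cG$, the Picard series converges in $C_TL^2$ and in every $L^r([-T,T]\times\T^d)$. Its sum $u$ solves \eqref{NLS} in Duhamel form.
\item[ii)] Let $m_j$ be finitely supported multipliers with $|m_j|\le1$ and $m_j\to1$ pointwise. Let $u_j$ be the maximal smooth solution with datum $m_j(D)\phi^\omega$. For every $\theta>0$, the probability that $\cG$ occurs and that $u_j$ either fails to exist on $[-T,T]$ or satisfies $\|u_j-u\|_{C_TL^2}>\theta$ tends to zero.
\end{itemize}
Moreover:
\begin{itemize}
\item[iii)] If also $\|\psi\|_{L^2}\le M$, there is an event $\cG'$ with $\PP(\cG')\ge1-\varepsilon$ on which i) holds for both $\phi$ and $\psi$, and the two solutions satisfy
\[
\|u-v\|_{L^r(\cG';C_TL^2)}\le C_r\|\phi-\psi\|_{L^2}.
\]
\end{itemize}
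\end{main}

Letting $\varepsilon\to0$, we obtain a local solution for almost every $\omega$. The same conclusion holds for any independent symmetric random variables $g_\xi$ with bounded variances, such as Gaussian or Steinhaus variables. Indeed, $(g_\xi)$ has the law of $(h_\xi g_\xi)$ with $h$ independent of $g$, and we can apply Theorem \ref{T1} conditionally on $g$.

\begin{main}\label{T2}
Let $\phi\in L^2(\T^d)$, and let $T$ and $\cG$ be given by Theorem \ref{T1} for the nonlinearity $|u|^2u$. For almost every $\omega\in\cG$, the hierarchy \eqref{GP} with data $|\phi\rangle\langle\phi|^{\otimes k}$ has a Duhamel solution $\gamma^{(k)}\in C([-T,T];L^2(\T^{2dk}))$. It satisfies $\|\gamma^{(k)}(t)\|_{L^2}=\|\phi\|_{L^2}^{2k}$ and, for some $C$ independent of $j$ and $k$,
\[
\sup_{|t|\le T}\big\|[B_{j,k+1}]^\omega\gamma^{(k+1)}(t)\big\|_{L^2(\cG\times\T^{2dk})}\le C^k .
\]
\end{main}

The last estimate is a probabilistic form of the bound of Klainerman and Machedon \cite{KM}. Our third result shows that $L^2$ cannot be replaced by a larger Sobolev space in Theorem \ref{T1} i), even after renormalization.

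\begin{main}\label{T3}
Let $d\ge2$. Consider the nonlinearity $(|u|^2-c)u$, where $c$ is independent of $x$ but may depend on the data and on their truncation. There exist $\phi\in\bigcap_{\alpha<0}H^\alpha(\T^d)$ and Fourier truncations $\phi_N\to\phi$ such that, for each $t\neq0$, the spatial mean of the first Picard iterate of $\phi_N^\omega$ is not bounded in probability.
\end{main}

Our results are local in time. Uniqueness is understood in the sense of Theorem \ref{T1} ii), and we do not claim unconditional uniqueness. Theorem \ref{T3} concerns the Picard iterates only.

\subsection{Previously known results}
For $\pm|u|^{p-1}u$, the deterministic local theory on $\T^d$ reaches the scaling exponent $\alpha_c=\frac d2-\frac2{p-1}$ when $\alpha_c>0$; see \cite{B93,BD,KV,KK}. It covers $L^2$ only for the cubic equation on the circle. For the cubic equation on $\T^2$, where $\alpha_c=0$, Herr and Kwak \cite{HK1,HK2} treat every $\alpha>0$, while Kishimoto \cite{Ki} showed that the flow is not smooth in $L^2$.

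The randomization of a general function was introduced into the Cauchy theory of wave equations by Burq and Tzvetkov \cite{BT}. For the NLS on $\R^d$, general data are treated in \cite{BOP,SSW,CFU}, among other works, by means of smoothing estimates which are not available on the torus.

The periodic theory has developed around Gaussian data with the prescribed profile $|\widehat\phi(\xi)|=\langle\xi\rangle^{-\alpha-d/2}$. We refer to Bourgain \cite{B96}, Colliander and Oh \cite{CO}, Nahmod and Staffilani \cite{NS}, Yue \cite{Y} and, for non-algebraic powers, Luo \cite{L}. The strongest result of this kind for odd powers is due to Deng, Nahmod and Yue \cite{DNY}. After Wick ordering, it covers all $\alpha>-\frac1{p-1}$.

These works combine the pointwise decay of the profile with lattice point counting in balls. A general $L^2$ function has no rate of decay, and its spectrum may lie on lines, on spheres or on very sparse sets. Hence Theorem \ref{T1} and the theorem of \cite{DNY} do not imply each other. By Theorem \ref{T3}, $L^2$ is an endpoint for the Picard expansion once the profile is arbitrary.

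\subsection{Ideas and techniques used in the proofs}
The size of a frequency carries no information in our setting, so we order the modes by the size of their coefficients. After normalization, the measure $|\widehat\phi|^2$ has atoms of size at most $1/n$ away from its $n$ largest atoms. We expand the solution in trees, as in \cite{Ch,DH}, and we prove two counting bounds.

The first, Lemma \ref{L:res}, says that each leaf which is not paired with a nearby leaf makes a resonance less likely by a power of $n$. The second, Lemma \ref{L:supp}, says that a tree with $k$ nodes, $n$ available modes and prescribed resonance functions produces at most $n^{Ck^{1-c}}$ output frequencies, rather than $n^{Ck}$. It takes the place of Sobolev embedding and lets us work in the Wiener algebra. Both rest on the box theorem of Erd\H{o}s \cite{E}. Combinatorial geometry was used for resonances of arbitrary finite sets of frequencies on $\T^2$ in \cite{HK1}.

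Moment estimates for a tree with $k$ nodes lose a factor $k^{Ck}$, so they cannot sum the series by themselves. We cut the tree into pieces and distinguish two cases. If many leaves are unpaired within their pieces, the first counting bound absorbs the loss. If few are, we condition on the larger coefficients and apply the induction hypothesis to each piece, at a total cost $e^{o(k)}$. Conditioning on earlier scales is an idea from \cite{Br,DNY}.

Leaves which pair up within a piece yield no gain at all. This is the endpoint difficulty. We build an average over all such future pairings into the induction hypothesis. Then each scale costs only an exponential of its own mass, and these costs are summable.

\subsection{Organization of the paper}
Section \ref{S:not} sets up the tree expansion. Section \ref{S:count} contains the counting bounds, and Section \ref{S:ind} contains the induction. The three theorems are proved in Section \ref{S:main}.

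\section{Notation}\label{S:not}

Unless stated otherwise, $C$ and $c$ denote positive constants which depend only on $d,p,\lambda$.

\subsection{The Duhamel operator}
For $z=(\xi,\tau)\in\Z^d\times\Z$, let $e_z:=e^{i(\xi\cdot x-|\xi|^2t+\tau t)}$. Let $A$ be the space of sums $f=\sum_z f_ze_z$ with $\|f\|_A:=\sum_z|f_z|<\infty$. This is the Wiener algebra of $\T^{1+d}$. We identify a trigonometric polynomial $\sum c_\xi e^{i\xi\cdot x}$ with its free evolution $\sum c_\xi e_{(\xi,0)}$.

Fix $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$. For $0<T\le\frac12$ and $|t|\le\pi$, let
\[
\mathcal Df(t):=-i\lambda\chi(t/T)\int_0^te^{i(t-t')\Delta}f(t')\,dt' .
\]
Then $\mathcal De_{(\xi,q)}=\sum_\tau\kappa(q,\tau)e_{(\xi,\tau)}$, where $\kappa(q,\cdot)$ is the sequence of Fourier coefficients of
\[
-i\lambda\int_0^1t\chi(t/T)e^{i\theta qt}\,d\theta .
\]
For $q\neq0$, this function equals $-\lambda\chi(t/T)(e^{iqt}-1)/q$. With $\Psi(\tau):=T\langle T\tau\rangle^{-2}$, the two expressions give
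\[
\sum_\tau|\kappa(q,\tau)|\le C_0T,\qquad|\kappa(q,\tau)|\le C_0\langle q\rangle^{-1}\big(\Psi(\tau)+\Psi(\tau-q)\big).
\]
We call $(q,\tau)$ \emph{$R$-large} if $\max(|q|,|\tau|)>R$. After increasing $C_0=C_0(\lambda)$, we have for $R\ge T^{-2}$
\begin{equation}\label{kernel}
\sup_q\sum_{\tau:\ (q,\tau)\ R\text{-large}}|\kappa(q,\tau)|\le C_0R^{-1/2},\qquad\sum_{|q|,|\tau|\le R}|\kappa(q,\tau)|\le C_0\log R .
\end{equation}
We always assume that $C_0T\le1$.

\subsection{Trees and histories}
In our trees, the root $o$ is at the top, and each vertex is either a \emph{leaf} or a \emph{node} with $p$ ordered children. The \emph{size} $|\cT|$ is the number of nodes, and $\cT_v$ is the subtree with root $v$. There are at most $2^{pk+1}$ trees of size $k$. For $k\ge1$, each has at most $pk$ leaves.

Place an element of $A$ at each leaf, and apply $(f_1,\dots,f_p)\mapsto\mathcal D(\prod f_i^{\iota_i})$ at each node. This defines a map $\cT[\,\cdot\,]$ which is linear or conjugate linear in each entry. For trigonometric polynomials and $|t|\le T$, we have $u^{(k)}=\sum_{|\cT|=k}\cT[\phi^\omega]$.

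Give the root the sign $\iota_o=+$, and give the $i$-th child of $v$ the sign $\iota_v\iota_i$. A \emph{labelling} assigns a frequency $\xi_\ell\in\Z^d$ to each leaf $\ell$. It determines $\xi_v$ at the nodes through $\iota_v\xi_v=\sum_w\iota_w\xi_w$, where $w$ runs over the children of $v$. We put $y_v:=\iota_v(\xi_v,|\xi_v|^2)$ and define the \emph{resonance function} $\Phi_v\in\Z$ by
\begin{equation}\label{yv}
y_v=\sum_wy_w+(0,\Phi_v).
\end{equation}
Writing points of $\R^d\times\R$ as $y=(y',y'')$, we have
\begin{equation}\label{parab}
|y_v'|^2=\iota_vy_v''.
\end{equation}

A \emph{history} $\sigma$ assigns a pair $(q_v,\tau_v)\in\Z^2$ to each node. It is \emph{compatible} with the leaf data $z=(\xi_\ell,\tau_\ell)_\ell$ if
\begin{equation}\label{compat}
\Phi_v=\iota_vq_v-\sum_w\iota_w\tau_w\quad\text{at every node }v .
\end{equation}
Let $\kappa(\sigma):=\prod_v\kappa(q_v,\tau_v)^{\iota_v}$. If $|\cT|=k\ge1$ and we place $e_{z_\ell}$ at each leaf $\ell$, then
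\[
\cT[z]=\sum_{\sigma\text{ compatible with }z}\kappa(\sigma)\,e_{(\xi_o,\tau_o)} .
\]
We write $\cT^\Sigma$ when this sum is restricted to a set $\Sigma$ of histories. By \eqref{compat}, $q_v$ is determined by $z$ and by the $\tau_w$ of the children of $v$. Summing in $\tau_v$ from the root downwards therefore gives
\begin{equation}\label{triv}
\|\cT^\Sigma[z]\|_A\le(C_0T)^k\le1,\qquad\|\cT^\Sigma[z]\|_A\le(C_0R^{-1/2})^n .
\end{equation}
The second bound holds when $n$ prescribed nodes are $R$-large in every history of $\Sigma$.

\subsection{Pieces}
Consider a connected set of $k$ nodes, and let $n\ge1$. Repeatedly select a lowest node with at least $n$ remaining nodes in its subtree, and delete that subtree. At most $k/n$ nodes are selected, and the components of their complement have fewer than $n$ nodes. Hence a tree of size $k\geq1$ can be divided into connected sets of nodes, called \emph{pieces}, such that
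\begin{equation}\label{pieces}
\text{each piece has size at most }n,\text{ and there are at most }1+(p+1)k/n\text{ pieces}.
\end{equation}
A leaf \emph{belongs} to the piece containing its parent. We regard a piece as a tree. Its leaves are those which belong to it, together with its \emph{ports}, the nodes of other pieces attached directly below it. A pair of leaves of $\cT$ is \emph{internal} if both belong to the same piece, and \emph{crossing} otherwise.

\subsection{Polynomials in the random signs}
A \emph{pairing} is a family of disjoint pairs of leaves. A \emph{matching} of a set $X$ is a partition of $X$ into pairs and singletons. Let $\rho$ be either of these, and let $\mu$ be a measure on $\Z^d$. We denote by $\mu^\rho$ the product measure with one variable for each block of $\rho$. All leaves in a block receive that variable as their frequency.

Throughout, $a_\xi\ge0$ satisfies $\sum a_\xi^2\le1$, and $\nu$ is the measure with $\nu(\{\xi\})=a_\xi^2$.

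\begin{lemma}\label{L:rad}
Let $|X|=j$ and $r\ge2$, and let $g:(\Z^d)^X\to\mathbb C$ be finitely supported. Then
\[
\Big\|\sum_\xi g(\xi)\prod_{\ell\in X}a_{\xi_\ell}h_{\xi_\ell}\Big\|_{L^r(\Omega)}\le(rj)^{j/2}\sum_\rho\|g\|_{L^2(\nu^\rho)} .
\]
Here $\rho$ runs over the at most $j^j$ matchings of $X$, and $0^0=1$.
\end{lemma}

\begin{proof}
Order $X$. Given $\xi$, pair off consecutively the elements carrying each frequency, leaving the last one single if their number is odd. This defines a matching $\rho(\xi)$ whose singletons carry distinct frequencies.

Since $h_\xi^2=1$, the terms with $\rho(\xi)=\rho$ add up to a polynomial in the signs at the singletons. Its coefficient function is bounded by the integral of $|g|$ in the pair variables. Each Walsh function occurs at most $j!$ times, so the $L^2$ norm is at most $(j!)^{1/2}\|g\|_{L^2(\nu^\rho)}$. We conclude by Bonami's inequality \cite{Bon}, which states that $\|Q\|_{L^r}\le(r-1)^{j/2}\|Q\|_{L^2}$ for polynomials $Q$ of degree at most $j$ in independent signs.
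\end{proof}

\section{Counting on the paraboloid}\label{S:count}

Let $\theta_d:=2^{-d-1}$. The first lemma is a weighted form of the box theorem \cite{E}.

\begin{lemma}\label{L:box}
Let $\mu_0,\dots,\mu_d$ be discrete measures on $\R^d\times\R$ with mass at most $1$ and atoms of size at most $1/n$. Fix $\beta\in\R^d$, $\beta_0\in\R$ and a sign $\iota$. The set $H$ of tuples $(e_0,\dots,e_d)$ whose sum $e$ satisfies
\begin{equation}\label{quadric}
|e'|^2+\beta\cdot e'+\beta_0=\iota e''
\end{equation}
has product measure at most $((d+1)/n)^{\theta_d}$.
\end{lemma}

\begin{proof}
Apply the Cauchy-Schwarz inequality once in each variable. The measure of $H$, raised to the power $2^{d+1}$, is then at most the measure of the set of $(e_i,\tilde e_i)_{i}$ for which $\prod_i\{e_i,\tilde e_i\}\subset H$.

For such a box, mixed second differences of \eqref{quadric} show that the $d+1$ vectors $e_i'-\tilde e_i'$ are pairwise orthogonal. Hence one of them vanishes. For that index, the first difference of \eqref{quadric} gives $e_i=\tilde e_i$. The set where $e_i=\tilde e_i$ for some $i$ has measure at most $(d+1)/n$.
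\end{proof}

\subsection{The probability of a resonance}

\begin{lemma}\label{L:res}
Let $\cT$ be divided into $m$ pieces. Let $X$ be a set of $j\ge4dm$ leaves, and let $\rho$ be a matching of $X$ with no internal pair. Let $\mu$ have mass at most $1$ and atoms of size at most $1/n$, where $n\ge(d+1)^2$. Fix the frequencies at the leaves outside $X$. Then the set of labellings of $X$ for which all $\Phi_v$ take prescribed values has $\mu^\rho$-measure at most $n^{-cj}$.
\end{lemma}

\begin{proof}
Order the pieces so that each comes after all pieces below it. \emph{Mark} every singleton of $\rho$ and, in every pair, the leaf in the earlier piece. At least $j/2$ leaves are marked.

We go through the pieces in order. In a piece $P$, repeatedly select a lowest node $v\in P$ such that $\cT_v$ contains at least $d+1$ unused marked leaves of $P$. By minimality, there are at most $pd$ of these. Declare all of them used, and assign $d+1$ of them to $v$. At most $d$ marked leaves of $P$ remain unused. In total, we select at least $(j/2-dm)/(pd)\ge j/(4pd)$ nodes $v_1,v_2,\dots$.

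A leaf assigned to $v_i$ does not lie in $\cT_{v_{i'}}$ for $i'<i$. Its partner, if it has one, belongs to a later piece. So the partner does not lie in $\cT_{v_{i'}}$ for any $i'\le i$.

By \eqref{yv}, $y_{v_i}$ is the sum of the $y_\ell$ over the leaves of $\cT_{v_i}$, plus a prescribed vector. Thus \eqref{parab} at $v_i$ is an equation of the form \eqref{quadric} for the vectors $y_\ell$ of the $d+1$ leaves assigned to $v_i$. These variables do not occur in the equations at earlier nodes. We integrate in reverse order, and Lemma \ref{L:box} gives a factor $n^{-\theta_d/2}$ for each selected node.
\end{proof}

\subsection{The number of output frequencies}

\begin{lemma}\label{L:supp}
There exist $b\in(0,\frac16)$ and $C_1$, depending only on $d$ and $p$, with the following property. Let $|\cT|=k\ge1$ and $M\ge2$. Consider a family of labellings in which each leaf frequency $\xi_\ell$ and each $\Phi_v$ takes at most $M$ values. Then $\xi_o$ takes at most $M^{C_1k^{1-6b}}$ values.
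\end{lemma}

\begin{proof}
Write $\gamma=1-6b$. For a connected set $P$ of nodes with top node $v$, let $D(P)$ be the set of values of
\[
y_v-\sum_{w\text{ port of }P}y_w
\]
over the family. By \eqref{yv}, $|D(P)|\le M^{p+1}$ when $P$ is a single node. If $P$ is divided into connected sets $P_i$, each element of $D(P)$ is the sum of the elements $e_i\in D(P_i)$ given by the same labelling.

We prove by induction on $n=|P|$ that
\begin{equation}\label{claim}
|D(P)|\le M^{C_1n^\gamma}\quad\text{whenever $P$ has at most one port}.
\end{equation}
The lemma is the case $P=\cT$. Let $c_0:=(4p)^{-d-2}$ and $N:=2d/c_0$. For $n\le N$, \eqref{claim} holds if $C_1\ge(p+1)N$. Assume now that $n>N$.

\medskip
\textbf{Step 1:} Nested subtrees.

Descend from the top of $P$, always moving to the child with the most nodes of $P$ in its subtree. Each move divides this number by at most $2p$. Stopping whenever it has halved, we find nodes $v_1,\dots,v_{d+2}$ such that the sets $Q_g:=P\cap\cT_{v_g}$ satisfy
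\[
Q_0:=\emptyset\subset Q_1\subset\dots\subset Q_{d+2}=P,\qquad|Q_g\setminus Q_{g-1}|\ge c_0n .
\]

\textbf{Step 2:} A division of $P$.

Select at most $N$ nodes whose removal leaves components of size less than $n/N$. Add the nodes $v_g$ and the parent of the port, if there is one. Then close the set under lowest common ancestors, which at most doubles it. Divide $P$ into the selected single nodes and the components of the rest.

We obtain at most $N'$ parts $P_i$, with $N'=N'(d,p)$, each of size at most $n/N$. A component has at most one port, since otherwise it would contain the lowest common ancestor of two selected nodes. Hence $|D(P_i)|\le M_i:=M^{C_1|P_i|^\gamma}$ for all $i$.

Each set $Q_g\setminus Q_{g-1}$ is a union of parts. Its $d$ largest parts contain at most $c_0n/2$ nodes in total. So it has $d+1$ parts of size at least $c_1n$, where $c_1:=c_0/(2N')$.

\medskip
\textbf{Step 3:} Counting the tuples $(e_i)$.

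Let $w$ be the port of $P$, if there is one. For a labelling in the family, $y_{v_g}$ equals $e:=\sum_{P_i\subset Q_g}e_i$, plus $y_w$ if $w\in\cT_{v_g}$. Thus \eqref{parab} at $v_g$ is an equation of the form \eqref{quadric} for $e$, whose coefficients $\beta,\beta_0$ are affine functions of $Y=(\xi_w,|\xi_w|^2)$. If there is no port, they are zero.

Now regard $Y$ as a free variable in $\R^{d+1}$. Let $E_g$ be the affine subspace on which the first $g$ equations hold, with $E_0=\R^{d+1}$. It depends only on the $e_i$ with $P_i\subset Q_g$, and it is nonempty. The dimension can drop at most $d+1$ times, so $E_g=E_{g-1}$ for some $g\le d+2$.

We count the tuples for which this happens at a given $g$. Fix the $e_i$ in $Q_{g-1}$ and a point $Y\in E_{g-1}$. The $g$-th equation must hold with this $Y$. Fix all remaining $e_i$ except those of the $d+1$ large parts of $Q_g\setminus Q_{g-1}$. For these, apply Lemma \ref{L:box} to the counting measures on $D(P_i)$, divided by $M_i$. Summing in $g$, we obtain
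\[
|D(P)|\le(d+2)^2M^{-C_1\theta_d(c_1n)^\gamma}\prod_iM_i .
\]
By concavity, $\sum_i|P_i|^\gamma\le(N')^{6b}n^\gamma$. Choose $b$ so small that $(N')^{6b}\le1+\theta_dc_1/2$. Then
\[
|D(P)|\le(d+2)^2M^{C_1n^\gamma(1-\theta_dc_1/2)},
\]
which gives \eqref{claim} if $C_1$ is large enough.
\end{proof}

\section{The induction on the number of modes}\label{S:ind}

Fix the sequence $(a_\xi)$ and a family $\mathcal F$ of at most three functions $\phi$ with $|\widehat\phi(\xi)|\le a_\xi$. From now on, each leaf $\ell$ of a tree carries a function $\phi_\ell\in\mathcal F$, and this choice is part of the tree. We denote by $\Pi_S$ the projection onto the frequencies in $S$.

\subsection{The scales and the induction hypothesis}
Let $b$ be as in Lemma \ref{L:supp}, and let $K_0$ be sufficiently large in terms of $d,p,\lambda$. We define
\begin{equation}\label{scales}
\delta:=b^2/2,\qquad K_{s+1}:=K_s^{1/b},\qquad n_s:=\lceil\exp(K_s^b)\rceil,\qquad T:=n_0^{-2p}.
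\end{equation}
Choose nested sets $S_s$ consisting of $n_s$ frequencies with the largest $a_\xi$. Let $\nu_s$ be the restriction of $\nu$ to the complement of $S_s$. Its atoms have size at most $1/n_s$.

For every tree with $1\le|\cT|\le K_{s+1}$, we fix a division \eqref{pieces} with $n=K_s$. Next, we define weights $w_s$ on the pairs of leaves of trees of size at most $K_s$. Let $w_0:=pK_0$. For an internal pair, let $w_{s+1}$ be its weight $w_s$ in its piece. For a crossing pair, let $w_{s+1}:=K_{s+1}^2$. By induction,
\begin{equation}\label{weights}
1\le w_s\le K_s^2,\qquad\sum_{\ell'\neq\ell}\frac1{w_s(\ell,\ell')}\le1+\sum_{i\ge1}\frac p{K_i}\le2 .
\end{equation}
The weight of a pairing is the product of the weights of its pairs.

Let $I$ be a set of leaves, $z\in(\Z^{d+1})^I$, $\pi$ a pairing of leaves outside $I$, and $\eta\in(\Z^d)^\pi$. For a finite set $S\subset\Z^d$, let $\cT_S[z,\eta]$ be the value of $\cT$ on the following entries:
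\begin{itemize}
\item $e_{z_\ell}$ at each $\ell\in I$;
\item $e_{(\eta_B,0)}$ at both leaves of each pair $B\in\pi$;
\item $\Pi_S\phi_\ell^\omega$ at each remaining leaf.
\end{itemize}
For $|\cT|\le K_s$, we put
\begin{equation}\label{norm}
\|\cT\|_s^2:=\sup_{I,z}\ \sum_\pi w_s(\pi)\int\|\cT_{S_s}[z,\eta]\|_A^2\,d\nu_s^\pi(\eta),
\end{equation}
and we define $\|\cT^\Sigma\|_s$ in the same way. These quantities depend only on the signs in $S_s$.

Let $\beta_0:=2^{-p-2}e^{-p-1}$ and
\[
\beta_{s+1}:=\beta_s\exp\big(p\,\nu(S_{s+1}\setminus S_s)+K_s^{-\delta/4}\big),\qquad B_s(k):=\beta_s^k\exp(K_s^{1-\delta/2}).
\]
Since $\nu$ has mass at most $1$ and $\sum_sK_s^{-\delta/4}\le1$, we have
\begin{equation}\label{beta}
\beta_s\exp\big(p\,\nu_s(\Z^d)+K_s^{-\delta/4}\big)\le2^{-p-2}.
\end{equation}
Let $\cG_s$ be the event that $\|\cT\|_s<B_s(|\cT|)$ for all trees with $1\le|\cT|\le K_s$. The goal of this section is the following result.

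\begin{proposition}\label{P:ind}
We have $\cG_0=\Omega$ and $\PP(\cG_s\setminus\cG_{s+1})\le e^{-K_{s+1}}$ for all $s\ge0$.
\end{proposition}

We first note that the norms \eqref{norm} behave well under composition. For a pairing $\pi$ with only internal pairs, let $w(\pi)$ be the product of the weights $w_s$ in the pieces.

\begin{lemma}\label{L:comp}
Let a tree $\cT$ of any size be divided into pieces $P$ of size at most $K_s$. Let $\Sigma=\prod_P\Sigma_P$, where $\Sigma_P$ is a set of histories of $P$. For all $I$ and $z$,
\[
\sum_{\pi\text{ internal}}w(\pi)\int\|\cT^\Sigma_{S_s}[z,\eta]\|_A^2\,d\nu_s^\pi\le\prod_P\|P^{\Sigma_P}\|_s^2 .
\]
\end{lemma}

\begin{proof}
The left-hand side is an integral against a product measure, with one variable $(\pi|_P,\eta|_P)$ for each piece. Let $P$ be the top piece, and let $f_i$ be the values of the subtrees at its ports. They do not depend on the variable of $P$. Expand each $f_i$ in the functions $e_z$, and include the ports in the set $I$ in \eqref{norm}. By Minkowski's inequality, the $L^2$ norm in the variable of $P$ is at most $\|P^{\Sigma_P}\|_s\prod_i\|f_i\|_A$. The claim follows by induction on the number of pieces.
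\end{proof}

For a tree of size $k$ divided as in \eqref{pieces} with $n=K_s$, counting the pieces gives
\begin{equation}\label{prodB}
\prod_P2B_s(|P|)\le\big(\beta_se^{K_s^{-\delta/4}}\big)^k\exp(2K_s^{1-\delta/2}).
\end{equation}

\subsection{Two estimates for adding new modes}\label{S:new}
Let $1\le k=|\cT|\le K_{s+1}$, and let $m$ be the number of pieces. Let $S\supset S_s$ be finite. We call the frequencies in $S_s$ \emph{old} and those in $S\setminus S_s$ \emph{new}. Write $\nu_s=\mu+\mu'$, where $\mu$ is the restriction to $S$, and let $|\mu|$ be the mass of $\mu$. Given a pairing $\pi$, let $\pi_0$ and $\pi_\times$ be its internal and crossing parts.

Expand $\cT_S[z,\eta]$ over the frequencies of the leaves carrying $\Pi_S\phi_\ell^\omega$. In each piece and for each new frequency, pair off consecutively, in a fixed order, those of these leaves which carry it. This produces an internal pairing $\pi'$ and a set $U$ of leftover leaves. Sorting the terms by $U$, we obtain $\cT^\Sigma_S[z,\eta]=\sum_Uf_U^\Sigma$, where
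\begin{equation}\label{fU}
\begin{split}
f_U^\Sigma&=\sum_{\xi_U}g_U(\xi_U)\prod_{\ell\in U}a_{\xi_\ell}h_{\xi_\ell},\\
g_U(\xi_U)&=\sum_{\pi'}\int\vartheta(\pi',\xi_U,\xi')\,\cT^\Sigma_{S_s}[z,\eta,\xi_U,\xi']\,d\mu^{\pi'}(\xi').
\end{split}
\end{equation}
In the last expression, the leaves of $U$ and $\pi'$ carry the indicated free waves. The factor $\vartheta$ is deterministic and $|\vartheta|\le1$. It contains the ratios $\widehat{\phi_\ell}/a$ and the indicator of the sorting rule. In particular, it vanishes unless the frequencies $\xi_U$ are new and are distinct within each piece. The function $g_U$ depends only on the old signs.

We call the $|U|+2|\pi_\times|$ leaves in $U$ or in $\pi_\times$ \emph{loose}. For a random element $f$ of $A$, let
\[
[f]_r:=\sup_L\big(\mathbb E|Lf|^r\big)^{1/r},
\]
where $L$ runs over the linear functionals on $A$ of norm at most $1$. Let $[f]_{r,s}$ be the same quantity with the expectation taken conditionally on the old signs.

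\begin{lemma}\label{L:few}
Let $\Sigma=\prod_P\Sigma_P$. Fix $I$, $z$, $U$, $\pi_\times$ and the frequencies $\eta$ on $\pi_\times$. Then
\[
\Big(\sum_{\pi_0}w(\pi_0)\int[f_U^\Sigma]_{r,s}^2\,d(\mu')^{\pi_0}\Big)^{1/2}\le(r|U|)^{2|U|}\,e^{pk|\mu|}\prod_P\|P^{\Sigma_P}\|_s ,
\]
where $\pi_0$ runs over the internal pairings of the leaves which are neither loose nor in $I$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:rad}, applied to the new signs,
\[
[f_U^\Sigma]_{r,s}\le(r|U|)^{|U|/2}\sum_\rho\big\|\,\|g_U\|_A\big\|_{L^2(\nu^\rho)}.
\]
Each $\nu^\rho$ has mass at most $1$. It therefore suffices to bound $\sum_{\pi_0}w(\pi_0)\int\|g_U(\xi_U)\|_A^2\,d(\mu')^{\pi_0}$ for fixed $\xi_U$. By \eqref{weights},
\[
\sum_{\pi'}\frac{|\mu|^{|\pi'|}}{w(\pi')}\le\prod_{\{\ell,\ell'\}\text{ internal}}\Big(1+\frac{|\mu|}{w(\ell,\ell')}\Big)\le e^{pk|\mu|}.
\]
Hence, by the Cauchy-Schwarz inequality in \eqref{fU}, the quantity to be bounded is at most
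\[
e^{pk|\mu|}\sum_{\pi_0,\pi'}w(\pi_0)w(\pi')\iint\|\cT^\Sigma_{S_s}[z,\eta,\xi_U,\xi']\|_A^2\,d\mu^{\pi'}d(\mu')^{\pi_0}.
\]
Since $\mu+\mu'=\nu_s$, the double sum is a single sum over the internal pairings $\pi_0\cup\pi'$, with measure $\nu_s$ on each pair. We apply Lemma \ref{L:comp}, with the loose leaves added to $I$.
\end{proof}

\begin{lemma}\label{L:many}
Fix a history $\sigma$, together with $I,z,\pi,U$. If there are $j\ge4dm$ loose leaves, then
\[
\Big(\int[f_U^{\{\sigma\}}]_r^2\,d(\mu')^\pi\Big)^{1/2}\le(rpk)^{3pk}\,|\kappa(\sigma)|\,n_s^{-cj}.
\]
\end{lemma}

\begin{proof}
Fix $\eta$, $\pi'$ and $\xi'$, and let $O$ be the set of leaves carrying $\Pi_{S_s}\phi_\ell^\omega$ in \eqref{fU}. Apply Lemma \ref{L:rad} with $X=U\cup O$. For every $L$, the coefficient function is bounded by $|\kappa(\sigma)|$ times the indicator that $\sigma$ is compatible with the leaf data.

By the support properties of $\vartheta$, a matching $\rho$ contributes only if it splits into a matching $\rho_O$ of $O$ and a matching $\rho_U$ of $U$ with no internal pair. There are at most $(pk)^{2pk}$ choices of $(\pi',\rho)$. For each choice, we take the $L^2$ norm in $\eta$ and $\xi'$. We are left with the square root of the measure of the compatible labellings.

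By \eqref{compat}, compatibility prescribes every $\Phi_v$. Fix the variables of $\pi_0$, $\pi'$ and $\rho_O$. Lemma \ref{L:res}, applied to the matching $\rho_U\cup\pi_\times$ and the measure $\nu_s$, bounds the remaining measure by $n_s^{-cj}$.
\end{proof}

\subsection{Proof of Proposition \ref{P:ind}}
We have $\|\Pi_{S_0}\phi_\ell^\omega\|_A\le n_0^{1/2}$ and $\sum_\pi w_0(\pi)\le(1+p^2K_0^2)^{pk}$. Thus \eqref{triv} gives
\[
\|\cT\|_0\le(C_0Tn_0^p)^k<\beta_0^k,
\]
and $\cG_0=\Omega$.

For the inductive step, we use Subsection \ref{S:new} with $S=S_{s+1}$, so that $\mu'=\nu_{s+1}$. Put
\[
K:=K_{s+1},\qquad J:=K^{1-\delta},\qquad\Lambda:=e^{K^{4b}},\qquad R:=e^{K^3},\qquad r:=K^7 .
\]
By \eqref{scales},
\[
K_s=K^b,\qquad\log n_s\ge K^{2\delta},\qquad\log n_{s+1}\le2K^b,\qquad\Lambda\ge T^{-2}.
\]
Let $1\le k=|\cT|\le K$. Then $m\le CK^{1-b}\le J/(4d)$. As in the case $s=0$, every tree $\cT'$ for which the left-hand side is defined satisfies
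\begin{equation}\label{crude}
\|(\cT')^\Sigma\|_{s'}\le e^{C|\cT'|K^b}\sup_z\|(\cT')^\Sigma[z]\|_A,\qquad s'\in\{s,s+1\}.
\end{equation}
For fixed $I$ and $z$, we denote by $\|\cdot\|_*$ the $L^2$ norm in $(\pi,\eta)$ for the measure $\sum_\pi w_{s+1}(\pi)\nu_{s+1}^\pi$.

\medskip
\textbf{Step 1:} Removal of the extreme histories.

Call a piece \emph{large} if it contains a $\Lambda$-large node. Let $\Sigma_0$ be the set of histories with no $R$-large node and at most $K^{1-5b/2}$ large pieces. By \eqref{triv}, the other histories contribute at most
\[
KC_0R^{-1/2}+2^K(C_0\Lambda^{-1/2})^{K^{1-5b/2}}\le\exp(-K^{1+3b/2}/3)
\]
to $\|\cT[z]\|_A$. By \eqref{crude}, they contribute at most $\exp(-K^{1+b})$ to $\|\cT\|_{s+1}$.

We write
\[
\cT_S^{\Sigma_0}[z,\eta]=f^{\rm few}+f^{\rm many},
\]
where $f^{\rm few}$ is the sum of the $f_U^{\Sigma_0}$ with at most $J$ loose leaves. Let $X$ be the $L^r$ norm of $\|f^{\rm few}\|_A$ conditional on the old signs. Let $X'$ be the unconditional $L^r$ norm of $\|f^{\rm many}\|_A$.

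\medskip
\textbf{Step 2:} The Fourier support.

Let $\Sigma$ be a set of histories in which each $q_v$ and each $\tau_v$ takes at most $3\Lambda$ values. Fix $z,\pi,\eta$. By \eqref{compat}, Lemma \ref{L:supp} applies with $M=(3\Lambda)^{p+1}\ge n_{s+1}$. So the coefficients of $f_U^\Sigma$ vanish outside a deterministic set of cardinality at most
\[
3\Lambda\,M^{C_1K^{1-6b}}\le\exp(CK^{1-2b})\le e^J .
\]
Each coefficient is a functional of norm $1$. Therefore
\begin{equation}\label{support}
\big\|\,\|f_U^\Sigma\|_A\big\|_{L^r}\le e^J[f_U^\Sigma]_r ,
\end{equation}
and the same holds conditionally on the old signs, with $[\,\cdot\,]_{r,s}$.

\medskip
\textbf{Step 3:} Many loose leaves.

Apply \eqref{support} and Lemma \ref{L:many} to each single history in $\Sigma_0$. By \eqref{kernel}, $\sum_{\sigma\in\Sigma_0}|\kappa(\sigma)|\le(C_0K^3)^K$. The sum over $\pi$ and $U$, including the weights, costs at most $K^{CK}$. Hence, for all $I$ and $z$,
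\begin{equation}\label{manybound}
\|X'\|_*\le K^{CK}n_s^{-cJ}\le K^{CK}\exp(-cK^{1+\delta})\le\exp(-K^{1+\delta/2}).
\end{equation}

\textbf{Step 4:} Few loose leaves.

Suppose that $\cG_s$ occurs. Partition $\Sigma_0$ according to the set of large pieces and the histories of these pieces. Each class is a product $\Sigma=\prod\Sigma_P$ to which Step 2 applies.

If $P$ is not large, $\Sigma_P$ consists of all histories of $P$ with no $\Lambda$-large node. By \eqref{triv} and \eqref{crude},
\[
\|P^{\Sigma_P}\|_s\le\|P\|_s+e^{CK^{2b}}\Lambda^{-1/2}\le2B_s(|P|),
\]
because $B_s(|P|)\ge\beta_0^{K^b}$. If $P$ is large, $\Sigma_P$ is a single history $\sigma_P$. Then \eqref{crude} and \eqref{kernel} give
\[
\sum_{\sigma_P}\|P^{\{\sigma_P\}}\|_s\le e^{CK^{2b}}(C_0K^3)^{K^b}\le e^{C'K^{2b}}B_s(|P|).
\]
There are at most $2^m$ choices for the set of large pieces, each with at most $K^{1-5b/2}$ elements. Summing over the classes, we get
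\[
\sum_\Sigma\prod_P\|P^{\Sigma_P}\|_s\le2^me^{C'K^{1-b/2}}\prod_P2B_s(|P|)\le e^J\prod_P2B_s(|P|).
\]
There are at most $K^{CJ}$ choices of $(U,\pi_\times)$, and $w_{s+1}(\pi_\times)\le K^J$. We now combine \eqref{support}, Lemma \ref{L:few} and \eqref{prodB}. Recalling the definition of $\beta_{s+1}$, we obtain on $\cG_s$, for all $I$ and $z$,
\begin{equation}\label{fewbound}
\|X\|_*\le K^{CJ}\beta_{s+1}^k .
\end{equation}

\textbf{Step 5:} Uniformity in $z$.

Fix $\cT,I,\pi,\eta$. Consider all equations \eqref{compat}, as $\sigma$ runs over $\Sigma_0$ and the frequencies of the random leaves run over $S_{s+1}$. There are at most $e^{CK^4}$ of them. Each states that a polynomial of degree at most $2$ in $z$ vanishes, and such polynomials form a space of dimension $D\le CK^2$.

Call two values of $z$ equivalent if they satisfy the same equations. A class is determined by the linear span of the polynomials which vanish on it, hence by at most $D$ of them. (This is the usual count of zero patterns; compare \cite{RBG}.) So there are at most $e^{CK^6}$ classes. Within a class, $f^{\rm few}$ and $f^{\rm many}$ change only by a translation of the spatial frequency. This does not affect their norms.

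Call $\eta$ \emph{bad} if $\|f^{\rm few}\|_A>eX$ or $\|f^{\rm many}\|_A>eX'$ for some $z$. By Markov's inequality, a given $\eta$ is bad with probability at most $2e^{CK^6-K^7}$. There are at most $K^{CK}$ triples $(\cT,I,\pi)$. We use Fubini's theorem and Markov's inequality once more. Outside an event of probability $e^{-K}$, the bad set has $\nu_{s+1}^\pi$-measure at most $e^{-K^6}$ for every triple.

On the bad set, we use the bound $\|\cT_S^{\Sigma_0}[z,\eta]\|_A\le n_{s+1}^{pK}$. Its contribution to $\|\cT\|_{s+1}$ is at most $e^{CK^{1+b}-K^6/2}$.

\medskip
\textbf{Step 6:} Conclusion of the proof.

Suppose that $\cG_s$ occurs and that the exceptional event of Step 5 does not. By Steps 1 and 5, \eqref{manybound} and \eqref{fewbound},
\[
\|\cT\|_{s+1}\le eK^{CJ}\beta_{s+1}^k+5\exp(-K^{1+\delta/2})<\beta_{s+1}^k\exp(K^{1-\delta/2}).
\]
Here we used that $\beta_{s+1}^k\ge\beta_0^K$ and that $J\log K=o(K^{1-\delta/2})$. Thus $\cG_{s+1}$ occurs. \qed

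\section{The local-in-time results}\label{S:main}

\subsection{Convergence of the Picard series}
We keep the notation of Section \ref{S:ind}. Let $\cG:=\bigcap_s\cG_s$. By Proposition \ref{P:ind}, $\PP(\cG)\ge1-\sum_{s\ge1}e^{-K_s}$.

Write $\cT_S$ for $\cT_S[z,\eta]$ when $I$ and $\pi$ are empty. By \eqref{triv}, Lemma \ref{L:rad} and dominated convergence, $\cT_S(t,x)$ converges in every $L^r(\Omega)$ as $S$ increases to $\Z^d$, uniformly in $(t,x)$. We denote the limit by $\cT[\phi^\omega]$. The same argument shows that the limit is continuous, in the same sense, under pointwise convergence of the coefficients $\widehat{\phi_\ell}$ dominated by $a$.

\begin{proposition}\label{P:tree}
For every $r\ge2$ there exists $C_r$, depending only on $r,K_0,d,p,\lambda$, such that every tree of size $k$ satisfies
\[
\sup_{t,x}\|\cT[\phi^\omega](t,x)\|_{L^r(\cG)}\le C_r2^{-(p+1)k}.
\]
\end{proposition}

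\begin{proof}
For $k\le K_0$, this follows from Lemma \ref{L:rad} and \eqref{triv}. Otherwise, choose $s$ with $K_s<k\le K_{s+1}$. It suffices to bound $\cT_S(t,x)$ for all finite $S\supset S_s$. We write $\cT_S=\sum_Uf_U$ as in \eqref{fU}, and we put $J:=k^{1-\delta}$. Since $K_s\ge k^b$, we have $m\le Ck^{1-b}\le J/(4d)$ and $\log n_s\ge k^{2\delta}$. Evaluation at $(t,x)$ is a functional of norm $1$ on $A$.

For the terms with $|U|\le J$, we use the term $\pi_0=\emptyset$ in Lemma \ref{L:few}, with all histories allowed. The event $\cG_s$ depends only on the old signs. So by \eqref{prodB} and \eqref{beta}, the sum of these terms has $L^r(\cG_s)$ norm at most
\[
(rk)^{CJ}\exp(2k^{1-\delta/2})\,2^{-(p+2)k}.
\]

For the terms with $|U|>J$, let $R:=e^{k^3}$. By Lemma \ref{L:many} and \eqref{kernel}, the histories with no $R$-large node contribute at most $(rk)^{Ck}\exp(-ck^{1+\delta})$. By \eqref{triv} and Lemma \ref{L:rad}, the remaining histories contribute at most $(rk)^{Ck}R^{-1/2}$. Each of the three bounds is at most $C_r2^{-(p+1)k}$.
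\end{proof}

\subsection{Proof of Theorem \ref{T1}}
Replacing $u$ by $u/(2M)$ changes only $\lambda$, so we may assume that $M=\frac12$. Choose $K_0$ so large that $\sum_{s\ge1}e^{-K_s}\le\varepsilon$, and let $T$ be as in \eqref{scales}. Neither depends on $\phi$.

\medskip
\textbf{Step 1:} Proof of i).

Take $a=|\widehat\phi|$ and $\mathcal F=\{\phi\}$. By H\"older's inequality, the recursion \eqref{Picard} passes to the limit in $S$. Thus $u^{(k)}=\sum_{|\cT|=k}\cT[\phi^\omega]$ for $|t|\le T$. There are at most $2^{pk+1}$ trees of size $k$, so Proposition \ref{P:tree} gives the bound in i).

By Fubini's theorem, the series converges absolutely in every $L^r([-T,T]\times\T^d)$, almost surely on $\cG$. Summing \eqref{Picard} then shows that it converges in $C_TL^2$ and that its sum solves the Duhamel equation.

\medskip
\textbf{Step 2:} Proof of ii).

Keep the same sequence $a$. Let $\cG_s^j$ and $\cG^j$ be the events obtained with $\mathcal F=\{m_j(D)\phi\}$. The spectrum of $m_j(D)\phi$ lies in $S_s$ for some $s$. On $\cG^j$, Lemma \ref{L:comp} with $\pi=\emptyset$, \eqref{prodB} and \eqref{beta} bound each tree of size $k$ in $A$ by $C(s)2^{-(p+2)k}$. So the Picard series converges in $A$ and gives a bounded solution on $[-T,T]$. Bounded solutions are unique and retain the smoothness of their data. Hence this solution is $u_j$.

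We claim that $\PP(\cG\setminus\cG^j)\to0$. Fix $s_1$. For $s\le s_1$, the event $\cG_s$ is defined by finitely many strict inequalities. These involve finitely many signs, and they depend continuously on finitely many Fourier coefficients. Therefore $\cG\subset\cG^j_s$ for all $s\le s_1$ when $j$ is large. By Proposition \ref{P:ind},
\[
\limsup_j\PP(\cG\setminus\cG^j)\le\sum_{s>s_1}e^{-K_s},
\]
and the claim follows as $s_1\to\infty$.

Each term of the Picard series of $u_j$ converges to the corresponding term for $u$. On $\cG\cap\cG^j$, Proposition \ref{P:tree} bounds the tails of both series uniformly in $j$. Thus
\[
\sup_{|t|\le T,\,x}\|(u_j-u)(t,x)\|_{L^r(\cG\cap\cG^j)}\to0
\]
for every $r$. By the Duhamel formula, $\|u_j-u\|_{L^2(\cG\cap\cG^j;C_TL^2)}\to0$. This proves ii).

\medskip
\textbf{Step 3:} Proof of iii).

We may assume that $\phi\neq\psi$. Let $\zeta:=(\phi-\psi)/(2\|\phi-\psi\|_{L^2})$, and take
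\[
\mathcal F=\{\phi,\psi,\zeta\},\qquad a^2=|\widehat\phi|^2+|\widehat\psi|^2+|\widehat\zeta|^2 .
\]
Let $\cG'$ be the corresponding event. For a tree of size $k$, the difference of its values on $\phi^\omega$ and on $\psi^\omega$ telescopes. It equals $2\|\phi-\psi\|_{L^2}$ times a sum of at most $pk+1$ trees with leaves in $\mathcal F$. By Proposition \ref{P:tree},
\[
\sup_{|t|\le T,\,x}\|(u-v)(t,x)\|_{L^r(\cG')}\le C_r\|\phi-\psi\|_{L^2}.
\]
The Duhamel formula and H\"older's inequality now give iii). \qed

\subsection{Proof of Theorem \ref{T2}}
Let $u$ be the solution of the cubic equation given by Theorem \ref{T1}. Its mass is conserved, by part ii). Put
\[
v:=R^\omega u,\qquad N(v):=R^\omega(|u|^2u),\qquad\gamma^{(k)}:=|v\rangle\langle v|^{\otimes k}.
\]
Since $(R^\omega)^2$ is the identity, $v(0)=\phi$ and $i\partial_tv+\Delta v=N(v)$. By definition, $[B_{j,k+1}]^\omega\gamma^{(k+1)}$ is obtained from $\gamma^{(k)}$ by replacing its $j$-th factor with
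\[
|N(v)\rangle\langle v|-|v\rangle\langle N(v)| .
\]
As $N(v)\in L^1_tL^2_x$, the product rule gives \eqref{GP} in Duhamel form. Finally,
\[
\|[B_{j,k+1}]^\omega\gamma^{(k+1)}(t)\|_{L^2}\le2\|\phi\|_{L^2}^{2k-1}\|u(t)\|_{L^6}^3 ,
\]
and the last assertion follows from Theorem \ref{T1} i) with $r=6$. \qed

\subsection{Proof of Theorem \ref{T3}}
Let
\[
\phi_N:=\sum_{n=1}^N\big(e^{i2^nx_1}+e^{i2^nx_2}+e^{i2^n(x_1+x_2)}\big).
\]
This sequence converges in $H^\alpha$ for every $\alpha<0$. Since $\phi_N$ has mean zero, the term $cu$ does not contribute to the mean $Z_N$ of the first iterate. Thus $Z_N$ is a polynomial of degree at most $3$ in the signs.

For each $n\le N$, the three frequencies in the $n$-th summand form a rectangle with the origin, so their interaction is exactly resonant. The product of their three signs therefore occurs in $Z_N$ with coefficient $-2it$. It follows that $\mathbb E|Z_N|^2\ge4t^2N$. By Bonami's inequality and the Paley-Zygmund inequality, $\PP(|Z_N|\ge|t|\sqrt N)\ge c$. \qed

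\begin{thebibliography}{99}
\bibitem{BOP} \'A. B\'enyi, T. Oh, O. Pocovnicu, \emph{On the probabilistic Cauchy theory of the cubic nonlinear Schr\"odinger equation on $\R^d$, $d\ge3$}, Trans. Amer. Math. Soc. Ser. B 2 (2015), 1--50.
\bibitem{Bon} A. Bonami, \emph{\'Etude des coefficients de Fourier des fonctions de $L^p(G)$}, Ann. Inst. Fourier 20 (1970), 335--402.
\bibitem{B93} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I}, Geom. Funct. Anal. 3 (1993), 107--156.
\bibitem{B96} J. Bourgain, \emph{Invariant measures for the 2D-defocusing nonlinear Schr\"odinger equation}, Comm. Math. Phys. 176 (1996), 421--445.
\bibitem{BD} J. Bourgain, C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015), 351--389.
\bibitem{Br} B. Bringmann, \emph{Almost sure local well-posedness for a derivative nonlinear wave equation}, Int. Math. Res. Not. (2021).
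\bibitem{BT} N. Burq, N. Tzvetkov, \emph{Random data Cauchy theory for supercritical wave equations I: local theory}, Invent. Math. 173 (2008), 449--475.
\bibitem{CFU} J.-B. Casteras, J. F\"oldes, G. Uraltsev, \emph{Higher order expansion for the probabilistic local well-posedness theory for a cubic nonlinear Schr\"odinger equation}, arXiv:2401.08872.
\bibitem{Ch} M. Christ, \emph{Power series solution of a nonlinear Schr\"odinger equation}, Ann. of Math. Stud. 163 (2007), 131--155.
\bibitem{CO} J. Colliander, T. Oh, \emph{Almost sure well-posedness of the cubic nonlinear Schr\"odinger equation below $L^2(\T)$}, Duke Math. J. 161 (2012), 367--414.
\bibitem{DH} Y. Deng, Z. Hani, \emph{Full derivation of the wave kinetic equation}, Invent. Math. 233 (2023), 543--724.
\bibitem{DNY} Y. Deng, A. Nahmod, H. Yue, \emph{Random tensors, propagation of randomness, and nonlinear dispersive equations}, Invent. Math. 228 (2022), 539--686.
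\bibitem{E} P. Erd\H{o}s, \emph{On extremal problems of graphs and generalized graphs}, Israel J. Math. 2 (1964), 183--190.
\bibitem{HK1} S. Herr, B. Kwak, \emph{Strichartz estimates and global well-posedness of the cubic NLS on $\T^2$}, arXiv:2309.14275.
\bibitem{HK2} S. Herr, B. Kwak, \emph{Global well-posedness of the cubic nonlinear Schr\"odinger equation on $\T^2$}, arXiv:2502.17073.
\bibitem{KV} R. Killip, M. Vi\c{s}an, \emph{Scale invariant Strichartz estimates on tori and applications}, Math. Res. Lett. 23 (2016), 445--472.
\bibitem{Ki} N. Kishimoto, \emph{Remark on the periodic mass critical nonlinear Schr\"odinger equation}, Proc. Amer. Math. Soc. 142 (2014), 2649--2660.
\bibitem{KM} S. Klainerman, M. Machedon, \emph{On the uniqueness of solutions to the Gross-Pitaevskii hierarchy}, Comm. Math. Phys. 279 (2008), 169--185.
\bibitem{KK} B. Kwak, S. Kwon, \emph{Critical local well-posedness of the nonlinear Schr\"odinger equation on the torus}, arXiv:2411.17147.
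\bibitem{L} Y. Luo, \emph{Almost sure local well-posedness for the nonlinear Schr\"odinger equations on $\T^d$ with non-algebraic nonlinearity}, arXiv:2608.04643.
\bibitem{NS} A. Nahmod, G. Staffilani, \emph{Almost sure well-posedness for the periodic 3D quintic nonlinear Schr\"odinger equation below the energy space}, J. Eur. Math. Soc. 17 (2015), 1687--1759.
\bibitem{RBG} L. R\'onyai, L. Babai, M. Ganapathy, \emph{On the number of zero-patterns of a sequence of polynomials}, J. Amer. Math. Soc. 14 (2001), 717--735.
\bibitem{SSW} J. Shen, A. Soffer, Y. Wu, \emph{Almost sure well-posedness and scattering of the 3D cubic nonlinear Schr\"odinger equation}, arXiv:2110.11648.
\bibitem{So} V. Sohinger, \emph{Local existence of solutions to randomized Gross-Pitaevskii hierarchies}, Trans. Amer. Math. Soc. 368 (2016), 1759--1835.
\bibitem{SoSt} V. Sohinger, G. Staffilani, \emph{Randomization and the Gross-Pitaevskii hierarchy}, Arch. Ration. Mech. Anal. 218 (2015), 417--485.
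\bibitem{Y} H. Yue, \emph{Almost sure well-posedness for the cubic nonlinear Schr\"odinger equation in the super-critical regime on $\T^d$, $d\ge3$}, arXiv:1808.00657.
\end{thebibliography}

\end{document}
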